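\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dee}{\partial}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
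\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title[The Novikov-Veselov Equation with Bounded Data]
{Global Solutions for the Novikov-Veselov Equation without Decay at Infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the zero-energy Novikov-Veselov equation has a unique global
classical solution for every real initial datum $q_0\in W^{10,\infty}(\R^2)$
whose Schr\"odinger operator $-\dbar\dee+q_0$ is nonnegative. Nothing is
assumed about size, periodicity, or behavior at infinity. The global existence
theorems of Music and Perry and of Nachman, Perry and Tataru require the data
to decay. Our result applies to quasi-periodic data with arbitrary frequencies,
to large perturbations of line solitons, and to the equation at any energy at
or below the bottom of the spectrum. Since the scattering transform is not
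available for such data, we replace Faddeev's solutions by solutions with Airy
asymptotics and recover the evolution from their periods.
\end{abstract}
\maketitle

\section{Introduction}

The Novikov-Veselov (NV) equation at zero energy is the nonlocal dispersive
system
\begin{equation}\label{NV}
q_t=\dee^3q+\dbar^3q-3\dee(uq)-3\dbar(\bar uq),\qquad \dbar u=\dee q .
\end{equation}
The unknown $q(x,t)$ is real, $u(x,t)$ is complex, $x=x_1+ix_2$, and
\[
\dee=\tfrac12(\dee_{x_1}-i\dee_{x_2}),\qquad
\dbar=\tfrac12(\dee_{x_1}+i\dee_{x_2}).
\]
If $q$ is independent of $x_2$ and $u=q$, then \eqref{NV} is the
Korteweg-de Vries (KdV) equation. Substituting $q=v-E$, with $E$ a real
constant, gives the NV equation at energy $E$:
\begin{equation}\label{NVE}
v_t=\dee^3v+\dbar^3v-3\dee(uv)-3\dbar(\bar uv)+3E(\dee u+\dbar\bar u),
\qquad \dbar u=\dee v .
\end{equation}
Different energies lead to different theories for decaying solutions, but for
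bounded solutions they are all the same problem.

Veselov and Novikov \cite{VN}, following Manakov \cite{Man}, obtained
\eqref{NV} as a flow preserving the zero-energy spectral data of
$L=-\dbar\dee+q$. It is locally well-posed in $H^s(\R^2)$ for $s>-1$
\cite{CCR}; see \cite{Ang,AG} for earlier results and \cite{AG} for the torus.
However, Taimanov and Tsarev \cite{TT} found smooth decaying solutions which
become singular in finite time. Music and Perry \cite{MP} proposed that bound
states of $L$ are the only obstruction to global existence, so that the
condition
\begin{equation}\label{pos}
\int |\dee\varphi|^2+q_0|\varphi|^2\,dm\ge0
\quad\text{for all }\varphi\in C_c^\infty(\R^2)
\end{equation}
on the initial datum should be sufficient. They proved this for $q_0$ in the
weighted space $W^{5,p}_\rho$, with $1<p<2$ and $\rho>1$, extending work on
potentials of conductivity type \cite{LMSS,Per}. Nachman, Perry and Tataru
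\cite{NPT} have since reached the scale-invariant space $\dot H^{-1}+L^1$. For
decaying $v$ and $E<0$, the inverse scattering theory below the ground state is
due to Grinevich and Novikov \cite{GN}.

All of this work uses decay in order to define scattering data. Condition
\eqref{pos}, on the other hand, makes sense for any bounded potential, and many
of the characteristic solutions of NV do not decay. Examples are the finite-gap
solutions of \cite{VN} and the line solitons, whose perturbations were studied
numerically in \cite{KK}. In one dimension, global flows for non-decaying data
have been constructed for KdV by Kotani \cite{Kot} and for the cubic
Schr\"odinger equation by Kotani, Wang, Xu and Zhang \cite{KWXZ}; see also
\cite{CKV} for uniqueness. These constructions rest on the Weyl functions of an
ordinary differential operator. We show here that \eqref{pos} implies global
existence for NV with no condition at infinity other than boundedness.

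To state the result, write $\|\cdot\|_n$ for the norm of $W^{n,\infty}(\R^2)$.

\begin{definition}\label{def:sol}
A \emph{classical solution} on an interval $I\ni0$ is a pair $(q,u)$ satisfying
\eqref{NV} such that
\begin{itemize}
\item[(i)] $q_t$, $u$, $\nabla u$ and $\nabla^jq$, $0\le j\le3$, are continuous
on $\R^2\times I$,
\item[(ii)] $\|q(t)\|_3$ is locally bounded on $I$, and
\item[(iii)] $u(x,t)=o(|x|)$ as $|x|\to\infty$, for each $t$.
\end{itemize}
The solution is \emph{normalized} if $u(0,t)=0$ for all $t$.
\end{definition}

The constraint $\dbar u=\dee q$ determines $u$ only up to a function of $t$,
and this freedom amounts to a choice of moving frame. If $s\in C^1(I;\C)$ and
$s(0)=0$, then the \emph{shift}
\begin{equation}\label{shift}
q^s(x,t)=q(x+s(t),t),\qquad u^s(x,t)=u(x+s(t),t)-\tfrac13\dot s(t)
\end{equation}
is again a solution. As $u$ is Lipschitz in $x$ (see \eqref{uform}), every
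solution can be normalized by solving $\dot s=3u(s,t)$.

\begin{theorem}\label{thm:main}
Let $n\ge4$, and let $q_0\in W^{n+6,\infty}(\R^2)$ be real and satisfy
\eqref{pos}. Then \eqref{NV} has a unique normalized classical solution on $\R$
with $q(0)=q_0$. For every $t$ the potential $q(t)$ satisfies \eqref{pos}, and
\begin{equation}\label{bound}
\sup_{|t|\le T}\|q(t)\|_n\le C\bigl(n,T,\|q_0\|_{n+6}\bigr)
\quad\text{for all }T>0 .
\end{equation}
If a sequence of such data is bounded in $W^{10,\infty}$ and converges locally
uniformly to $q_0$, then the solutions converge to $(q,u)$ locally uniformly on
$\R^2\times\R$.
\end{theorem}

In particular the flow preserves the class $C_b^\infty$ of functions all of
whose derivatives are bounded. We draw two consequences.

\begin{corollary}\label{cor:E}
Let $v_0\in W^{10,\infty}(\R^2)$ be real. Then \eqref{NVE} has a unique global
normalized classical solution with $v(0)=v_0$ for every
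$E\le\inf\operatorname{spec}(-\dbar\dee+v_0)$.
\end{corollary}

For example, $v_0$ may be the line soliton
$-\frac12\kappa^2\operatorname{sech}^2(\kappa x_1)$ plus any real
$\phi\in W^{10,\infty}$, as long as $E\le-\frac14\kappa^2+\inf\phi$.

\begin{corollary}\label{cor:AP}
Let $q_0\in C_b^\infty$ be real and satisfy \eqref{pos}. Suppose that
$\dbar u_0=\dee q_0$ and that $q_0$ and $u_0$ are Bohr almost periodic. Then
there is a global classical solution with initial value $(q_0,u_0)$ which is
almost periodic in $x$ for every $t$. Its frequencies lie in the group
generated by those of $(q_0,u_0)$.
\end{corollary}

Such a function $u_0$ exists whenever $q_0$ has an absolutely convergent
Fourier series, because $\dbar^{-1}\dee$ has a unimodular symbol. Thus smooth
quasi-periodic data need no Diophantine condition.

Hypothesis \eqref{pos} cannot be relaxed to $L\ge-\eps$ for any $\eps>0$.
Indeed, the scaling $q\mapsto\lambda^2q(\lambda x,\lambda^3t)$ makes the data
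of \cite{TT} as small in $L^\infty$ as we like, and the uniqueness theorem in
Appendix \ref{app} holds without \eqref{pos}. Our smoothness assumption is
stronger than those of \cite{MP,NPT}, and we have not tried to optimize it.

The proof starts from a formula for the solution with datum
$q_0=e^{-f}\dbar\dee e^f$, where $f\in C_c^\infty$ is real. Let
$\omega=e^{2\pi i/3}$, $A_j(z)=\omega^j\Ai(\omega^jz)$, and
$\eps=(3t)^{1/3}$. For each $x$ and each $t>0$ we find solutions
$w_0,w_1,w_2$ of $\dbar w+(\dee f)\bar w=0$, with sum zero, such that $w_j$
behaves at infinity like $i\eps^{-1}A_j((z-x)/\eps)$. Then
\begin{equation}\label{formula}
\psi(x,t)=\sum_{j=0}^2\int_{\omega^{-j}[0,\infty)}\im\bigl(e^fw_j\,dz\bigr)
\end{equation}
is positive, and $q=\dbar\dee\psi/\psi$ solves NV. The point of
\eqref{formula} is that it can be estimated in terms of the derivatives of $f$,
whatever the size of the support of $f$.

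There are two main difficulties. First, the Airy asymptotics couple the $w_j$
into a $2\times2$ system, so the Liouville theorem for pseudo-analytic
functions no longer gives uniqueness. We use instead a Fredholm determinant
whose logarithm is superharmonic in $x$. Second, the estimates must survive as
the support of $f$ fills the plane. A change of variables in the Airy functions
turns the problem into a Fredholm equation which depends continuously on
$\nabla f$ in the \emph{local} topology. We then show that a null vector for a
non-decaying potential could be deformed into a null vector for a compactly
supported one, which is impossible.

Several ingredients have known antecedents. The passage from $L$ to a
first-order equation is the Miura map of \cite{Bog,Per}. Solutions with a
nonlinear holomorphic phase were introduced by Bukhgeim \cite{Buk} for the
inverse boundary value problem, where the phase is quadratic. Our determinant
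identity is a version of the tau-function formula for the Davey-Stewartson
system. The derivation of the Lax pair follows the Baker-Akhiezer argument of
\cite{Kri,VN}, and our proof of reality adapts the closed one-form of Grinevich
and Manakov (see \cite{Gri} and \cite[\S5]{MP}). Uniform bounds are derived
from compactness and translation covariance in \cite{KWXZ} as well. The frame
used for Corollary \ref{cor:AP} is modeled on Serfati's treatment of bounded
Euler flows \cite{Ser}.

Section \ref{sec:pre} collects facts about $\dbar$ and the Airy functions. In
Section \ref{sec:airy} we solve the Airy problem for compactly supported
potentials, and in Section \ref{sec:sym} we show that \eqref{formula} yields a
solution of NV for $t>0$. Section \ref{sec:cont} contains the estimates that
are uniform in the support. The theorem and its corollaries are proved in
Section \ref{sec:solve}, and Section \ref{sec:open} lists some open problems.
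Uniqueness is proved in Appendix \ref{app}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation}
We identify $\R^2$ with $\C$ and write $dm$ for Lebesgue measure. We set
$\jb z=(1+|z|^2)^{1/2}$, $\ell(z)=\log(2+|z|)$, and
$L^2_\delta=\{g:\jb z^\delta g\in L^2\}$. Elements of $\C^2$ are rows unless we
say otherwise, and bars act entrywise. Most of our operators are only
real-linear, so their indices, traces and determinants are taken over $\R$. We
fix a smooth $\chi:\C\to[0,1]$ with $\chi=0$ for $|z|\le1$ and $\chi=1$ for
$|z|\ge2$.

\subsection{The $\dbar$-Problem}
Let $P$ be convolution with $1/(\pi z)$. It is compact on $L^2(\Omega)$ for
every disc $\Omega$.

\begin{lemma}\label{lem:iso}
For $-1<\delta<0$, $\dbar$ is an isomorphism from
$\{g\in L^2_\delta:\nabla g\in L^2_{\delta+1}\}$ onto $L^2_{\delta+1}$, with
inverse $P$.
\end{lemma}

The bound $P:L^2_{\delta+1}\to L^2_\delta$ is in \cite{NW,SU}. The bound for
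$\dee P$ holds because $\jb z^{2\delta+2}$ is an $A_2$ weight, and injectivity
is Liouville's theorem. Next we recall the similarity principle \cite{Vek}.

\begin{lemma}\label{lem:sim}
Let $w\in C^1(\C)$ satisfy $|\dbar w|\le B|w|$ and $w(z_0)\ne0$.
\begin{itemize}
\item[(i)] The zeros of $w$ are isolated, and the mean of $\log|w|$ over
$|z-z_0|<r$ is at least $\log|w(z_0)|-4Br$.
\item[(ii)] If $\dbar w$ has compact support, then $w$ does not tend to $0$ at
infinity.
\end{itemize}
\end{lemma}

\begin{proof}
For a disc $D$ of radius $r$, put $s=P(1_D\dbar w/w)$, where the quotient is
$0$ at zeros of $w$. Then $|s|\le2Br$, and $e^{-s}w$ is holomorphic in $D$.
This gives (i). For (ii), let $D$ contain the support of $\dbar w$, so that
$e^{-s}w$ is entire.
\end{proof}

We also need to invert $\dbar$ on bounded functions. Write
$1/(\pi z)=\kappa_0+\kappa_1$ with $\kappa_1=\chi/(\pi z)$.

\begin{lemma}\label{lem:P0}
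For $g\in W^{1,\infty}$ there is a unique $p=P_0g$ with $\dbar p=g$,
$p(0)=\dee p(0)=0$ and $\nabla p=o(|z|)$. It satisfies
\begin{equation}\label{P0}
|\nabla p(z)-\nabla p(z')|\le C\|g\|_1\,\ell(z-z'),\qquad
\|\nabla^jp\|_0\le C_j\|g\|_j\quad(j\ge2).
\end{equation}
If $j\geq1$ and $g_k\to g$ locally uniformly with $\|g_k\|_{j+1}$ bounded, then
$P_0g_k\to P_0g$ in $C^j_{\loc}$.
\end{lemma}

\begin{proof}
Uniqueness is Liouville's theorem. For existence, subtract a suitable function
$c_0+c_1z$ from
\[
\kappa_0*g(z)+\int\bigl[\kappa_1(z-\zeta)-\kappa_1(-\zeta)
-z\,(\dee\kappa_1)(-\zeta)\bigr]g(\zeta)\,dm(\zeta).
\]
The bracket is $O(|\zeta|^{-3})$ for fixed $z$. The estimates hold because
$\kappa_0\in L^1$, $\nabla^j\kappa_1\in L^1$ for $j\ge2$, and
$\|\nabla\kappa_1(z-\cdot)-\nabla\kappa_1(z'-\cdot)\|_{L^1}\le C\ell(z-z')$.
The last assertion follows by dominated convergence.
\end{proof}

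By Liouville's theorem, every classical solution therefore satisfies
\begin{equation}\label{uform}
u=\dee P_0q+u(0,t),\qquad |\dee P_0q|\le C\|q\|_1\ell,\qquad
|\nabla u|\le C\|q\|_2 .
\end{equation}

\subsection{Properties of the Airy functions}
For $j\in\mathbb Z/3$, let $A_j(z)=\omega^j\Ai(\omega^jz)$, and let $\Gamma_j$
be the ray $\omega^{-j}[0,\infty)$, oriented outward. Put
$h_j(z)=\frac23\re(\omega^jz)^{3/2}$, using the principal branch. We use the
following standard facts \cite[Chapter 9]{DLMF}:
\begin{gather}
A_j''=zA_j,\quad \sum_jA_j=0,\quad
A_jA_{j+1}'-A_j'A_{j+1}=\frac i{2\pi},\quad
\int_{\Gamma_j}A_j\,dz=\frac13,\label{Ai1}\\
\jb z^{1/4}|A_j(z)|+\jb z^{-1/4}|A_j'(z)|\le Ce^{-h_j(z)}\quad(z\in\C).
\label{Ai2}
\end{gather}
Note that $|\nabla h_j|\le|z|^{1/2}$. On the sector
$S_j=\{|\arg\omega^jz|\le\pi/3\}$ we have $h_j=|h_0|$ and
$h_{j\pm1}=-|h_0|$. Hence $h_j+h_{j+1}=0$ on $S_j\cup S_{j+1}$. Define
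\[
A=(A_0,A_1),\qquad
\bA=\begin{pmatrix}A_0&A_1\\A_0'&A_1'\end{pmatrix},\qquad
U(z)=\begin{pmatrix}0&1\\z&0\end{pmatrix},\qquad
M=\overline{\bA}\bA^{-1}.
\]
Then $\bA'=U\bA$, $U^2=zI$, $\dee M=-MU$ and $\dbar M=\overline UM$.

With $\Lambda(z)=\operatorname{diag}(\jb z^{-1/4},\jb z^{1/4})$, we measure a
row $\nu$ and a matrix $X$ at the point $z$ by
\[
|\nu|_*=|\nu\Lambda(z)|,\qquad |X|_*=|\Lambda(z)^{-1}X\Lambda(z)| .
\]
Thus $|\nu X|_*\le|\nu|_*|X|_*$, and $|U^{\pm1}|_*\le C|z|^{\pm1/2}$ for
$|z|\ge1$.

\begin{lemma}\label{lem:M}
$|M|_*$ is bounded on $\C$.
\end{lemma}

\begin{proof}
Replacing $(A_0,A_1)$ by $(A_j,A_{j+1})$ multiplies $\bA$ on the right by a
constant real matrix, so it does not change $M$. With this choice,
\eqref{Ai1} and \eqref{Ai2} give $|M|_*\le Ce^{-h_j-h_{j+1}}$, and the exponent
vanishes on $S_j$.
\end{proof}

\section{The Airy problem}\label{sec:airy}

For $x\in\C$ and $t>0$, let $\eps=(3t)^{1/3}$ and
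$A^{x,t}(z)=\eps^{-1}A((z-x)/\eps)$. This function is holomorphic in $z$ and
$x$, and
\begin{equation}\label{Axt}
3t\,\dee_z^2A^{x,t}=(z-x)A^{x,t},\qquad \dee_xA^{x,t}=-\dee_zA^{x,t},\qquad
\dee_tA^{x,t}=-\dee_z^3A^{x,t}.
\end{equation}
Any $W=(w_0,w_1):\C\to\C^2$ can be written uniquely as
$W=\mu_1A^{x,t}+\mu_2\dee_zA^{x,t}$ with scalar functions $\mu_1,\mu_2$. We
always put $w_2=-w_0-w_1$. Given $a\in C_c^\infty(\C)$ and $c\in\C$, the
\emph{Airy problem} is
\begin{equation}\label{AP}
\dbar_zW+a\overline W=0,\qquad
\mu=(\mu_1,\mu_2)\to(c,0)\quad\text{as }z\to\infty .
\end{equation}
It is covariant under scaling. For any $x'\in\C$, the substitution
\begin{equation}\label{scale}
W\mapsto\eps W(x'+\eps z),\qquad a\mapsto\eps a(x'+\eps z),\qquad
(x,t)\mapsto\Bigl(\frac{x-x'}\eps,\frac13\Bigr)
\end{equation}
takes solutions to solutions.

\begin{proposition}\label{prop:airy}
For every complex $a\in C_c^\infty(\C)$, problem \eqref{AP} has a unique
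solution $W^c(z;x,t)$. It is real-linear in $c$ and smooth in $(z,x,t)$. The
function $\mu$ is holomorphic near $z=\infty$, and its Laurent coefficients are
smooth in $(x,t)$.
\end{proposition}

\begin{proof}
Take $t=1/3$. Let $\bA_x=\bA(\cdot-x)$ and let $\Omega$ be a disc containing
the support of $a$. Since $W=\mu\bA_x$, problem \eqref{AP} is equivalent to
\begin{equation}\label{IE}
(I+K_x)W=cA(\cdot-x),\qquad K_xW=P\bigl(a\overline W\bA_x^{-1}\bigr)\bA_x,
\end{equation}
in $L^2(\Omega;\C^2)$. The operator $K_x$ is compact. We prove in three steps
that $I+\lambda K_x$ is injective for all $x\in\C$ and $\lambda\in[0,1]$.

(1) We first treat large $|x|$. Suppose that $(I+\lambda_kK_{x_k})W_k=0$ with
$W_k\ne0$ and $x_k\to\infty$. Normalize
$\nu_k=W_k\bA_{x_k}^{-1}\Lambda(x_k)$ in $L^2(\Omega)$. Then
\[
\nu_k=-\lambda_kP(a\bar\nu_kM_k),\qquad
M_k=\Lambda(x_k)^{-1}M(\cdot-x_k)\Lambda(x_k).
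\]
By Lemma \ref{lem:M}, $M_k$ is bounded in $L^\infty(\Omega)$. Moreover
$M_k=-(\dee M_k)V_k$, where
$V_k=\Lambda(x_k)^{-1}U(\cdot-x_k)^{-1}\Lambda(x_k)$ tends to $0$ in
$C^1(\overline\Omega)$. Integration by parts shows that $M_k\to0$ weak-$*$. As
$P$ is compact, a subsequence of $\nu_k$ converges strongly. Along it,
$a\bar\nu_kM_k\to0$ weakly, and so $\nu_k\to0$. This is a contradiction.

(2) Next we introduce a determinant. Let $K_\circ W=P(a\overline W)$. By Lemma
\ref{lem:sim}(ii), applied to each component, $I+\lambda K_\circ$ is
invertible. We have
\[
(K_x-K_\circ)W(z)=\int a(\zeta)\overline{W(\zeta)}\,G\,dm(\zeta),\qquad
G=\frac{\bA(\zeta-x)^{-1}\bA(z-x)-I}{\pi(z-\zeta)} .
\]
The kernel $G$ is entire in $(z,\zeta,x)$. Expanding it in a power series shows
that $K_x-K_\circ$ is trace class and is smooth in $x$ in the trace norm. Thus
\[
D(x,\lambda)=\det\bigl[(I+\lambda K_x)(I+\lambda K_\circ)^{-1}\bigr]
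\]
is real, smooth, and equal to $1$ at $\lambda=0$. It vanishes exactly when
$I+\lambda K_x$ has a kernel.

We claim that $\Delta_x\log D\le0$ wherever $D>0$. From $\bA'=U\bA$ we get
\[
\dee_xG=-\frac1\pi\,\bA(\zeta-x)^{-1}
\begin{pmatrix}0&0\\1&0\end{pmatrix}\bA(z-x),\qquad \dbar_xG=0 .
\]
Hence $\Delta_xK_x=0$, and there is a real-linear functional $\phi$ with
values in $\C$ such that
\[
\dee_{x_1}K_xW=\phi(W)A(\cdot-x),\qquad \dee_{x_2}K_xW=i\phi(W)A(\cdot-x).
\]
Let $R=(I+\lambda K_x)^{-1}$. Define $N:\C\to\C$ by
$Nc=\phi\bigl(R(cA(\cdot-x))\bigr)$, and write $Nc=\alpha c+\beta\bar c$. The
real trace of $N^2$ is $2\re\alpha^2+2|\beta|^2$, and that of $(iN)^2$ is
$-2\re\alpha^2+2|\beta|^2$. Therefore
\[
\Delta_x\log D=-\lambda^2\sum_{k=1}^2\tr\bigl[(R\,\dee_{x_k}K_x)^2\bigr]
=-\lambda^2\tr\bigl[N^2+(iN)^2\bigr]=-4\lambda^2|\beta|^2 .
\]

(3) By step (1), there is an $r$ such that $D>0$ for $|x|\ge r$ and all
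$\lambda\in[0,1]$. Let $d>0$ be the minimum of $D$ on
$\{|x|=r\}\times[0,1]$. Suppose that $D$ has a zero, and let $\lambda_*>0$ be
the least value of $\lambda$ at which this happens. For $\lambda<\lambda_*$,
step (2) and the minimum principle give $D\ge d$ on $|x|\le r$. Letting
$\lambda\to\lambda_*$ gives a contradiction.

Existence and uniqueness for general $t$ follow from \eqref{scale}. For general
$t$ the operator in \eqref{IE} is $I+K_\circ$ plus an operator with an entire
kernel depending smoothly on $(x,t)$. The remaining assertions follow from
this and elliptic regularity.
\end{proof}

\section{Symmetries of the Airy solutions}\label{sec:sym}

In this section $f\in C_c^\infty(\C)$ is real and $a=b:=\dee f$. If
$\dbar w+b\bar w=0$, then $\dbar(e^{-f}w)$ is real and $\dbar(e^fw)$ is purely
imaginary. Hence, if $W$ solves $\dbar W+b\overline W=0$, the one-forms
\[
\alpha_j=\re(e^{-f}w_j\,dz),\qquad \beta_j=\im(e^fw_j\,dz)
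\]
are closed. Define the \emph{periods} of $W$ by
\begin{equation}\label{periods}
\Pi_-(W)=\sum_j\int_{\Gamma_j}\alpha_j,\qquad
\Pi_+(W)=\sum_j\int_{\Gamma_j}\beta_j .
\end{equation}
By \eqref{Ai2}, the integrals converge whenever $\mu$ has polynomial growth.
Since $\sum w_j=0$, the periods do not change if all three rays are translated
by the same amount. They are therefore invariant under \eqref{scale}, with $f$
replaced by $f(x'+\eps z)$.

\begin{lemma}\label{lem:periods}
There is a smooth function $\psi(x,t)>0$ such that, for all $c\in\C$,
\[
\Pi_+(W^c)=\psi\,\im c,\qquad \Pi_-(W^c)=\psi^{-1}\re c .
\]
\end{lemma}

\begin{proof}
We may assume that $(x,t)=(0,1/3)$. We first show that, for $W=W^c$,
\begin{equation}\label{bilinear}
\Pi_+(W)\,\Pi_-(W)=\re c\,\im c .
\end{equation}
Let $\varphi_j$ be the primitive of $\alpha_j$ that tends to $0$ along
$\Gamma_j$. Then $\sum\varphi_j$ is constant, and its value at $0$ is
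$-\Pi_-(W)$. The form $\alpha_j\wedge\beta_l=\re(\bar w_jw_l)\,dm$ is symmetric
in $j$ and $l$. Hence
\[
\theta_j=\varphi_j\beta_{j+1}-\varphi_{j+1}\beta_j
\]
is closed. Also $\theta_j-\theta_{j-1}=\Pi_-(W)\beta_j$, because
$\sum\beta_j=0$. Let $C_j$ be the clockwise arc of $|z|=r$ from $\Gamma_j$ to
$\Gamma_{j+1}$. Stokes' theorem in the three circular sectors gives
\begin{equation}\label{stokes}
\lim_{r\to\infty}\sum_j\int_{C_j}\theta_j=-\Pi_-(W)\,\Pi_+(W).
\end{equation}

To compute the limit, consider the region where $|z|$ is large and
$|\arg\omega^jz|\le2\pi/3$. There $f=0$, and $\varphi_j=\re F_j$, where $F_j$
is the holomorphic primitive of $w_j$ that tends to $0$ along $\Gamma_j$. We
can choose polynomials $n_1,n_2$ in $1/z$ recursively so that
\[
n_1'+zn_2=\mu_1+O(z^{-5}),\qquad n_1+n_2'=\mu_2+O(z^{-5}),
\]
with $n_1=O(z^{-1})$ and $n_2=c/z+O(z^{-2})$. Integrate from infinity along
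$\Gamma_j$, and then along a circle to $z$. Since $e^{-h_j}$ increases along
this path, \eqref{Ai2} gives
\[
F_j=n_1A_j+n_2A_j'+O\bigl(|z|^{-3}e^{-h_j}\bigr).
\]
On $C_j$ we have $h_j+h_{j+1}=0$. Thus $F_jF_{j+1}=O(r^{-3/2})$ there, and by
\eqref{Ai1}
\[
F_jw_{j+1}-F_{j+1}w_j=\frac i{2\pi}(n_1\mu_2-n_2\mu_1)+O(r^{-2})
=-\frac{ic^2}{2\pi z}+O(r^{-2}).
\]
On the same arc,
\[
\theta_j=\tfrac12\im\bigl[(F_jw_{j+1}-F_{j+1}w_j)\,dz\bigr]
+\tfrac12\,d\im(\overline{F_j}F_{j+1}).
\]
The limit in \eqref{stokes} is therefore $-\frac12\im c^2$, which proves
\eqref{bilinear}.

The periods are real-linear forms in $c$. By \eqref{bilinear}, they equal
$\psi\im c$ and $\psi^{-1}\re c$, in one order or the other, for some real
$\psi\ne0$. Replace $f$ by $\lambda f$ with $0\le\lambda\le1$. By \eqref{IE}
the periods are continuous in $\lambda$, so neither the order nor the sign of
$\psi$ can change. At $\lambda=0$, \eqref{Ai1} gives $\Pi_+=\im c$ and
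$\Pi_-=\re c$.
\end{proof}

To find the equations satisfied by $\psi$, we expand $W^i$ at infinity.
Consider the expressions $\mu_1A^{x,t}+\mu_2\dee_zA^{x,t}$ in which $\mu_1$ and
$\mu_2$ are formal Laurent series in $1/z$, with finitely many positive powers
of $z$ and with coefficients smooth in $(x,t)$. Assign the order $2j$ to
$z^jA^{x,t}$ and the order $2j+1$ to $z^j\dee_zA^{x,t}$.

By \eqref{Axt}, the operators $\dee_z,\dee_x,\dbar_x,\dee_t$ act on these
expressions and commute. The operator $\dee_z$ raises the order by one and
multiplies the leading coefficient by $1$ or $1/(3t)$, so it is invertible. Put
$E_k=(-\dee_z)^kA^{x,t}$ for $k\in\mathbb Z$. Every expression is then uniquely
a series $\sum_{k\le k_0}\gamma_k(x,t)E_k$, and
\begin{equation}\label{Ek}
\dee_xE_k=E_{k+1},\qquad \dbar_xE_k=0,\qquad \dee_tE_k=E_{k+3}.
\end{equation}
The leading term of $E_{-1}$ is $-3tz^{-1}\dee_zA^{x,t}$. Therefore
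\begin{equation}\label{xi}
W^i\sim i\bigl(E_0+\xi_1E_{-1}+\xi_2E_{-2}+\cdots\bigr),\qquad
\xi_1=\frac i{3t}\lim_{z\to\infty}z\mu_2 .
\end{equation}

\begin{proposition}\label{prop:lax}
Let $q=\dbar_x\xi_1$ and $u=\dee_x\xi_1$. Then $q=\dbar\dee\psi/\psi$, and
$(q,u)$ satisfies \eqref{NV} for $t>0$.
\end{proposition}

\begin{proof}
In this proof $\dee$ and $\dbar$ act on $x$. Let $\cL$ be a differential
operator in $(x_1,x_2,t)$ with real coefficients independent of $z$. We claim
that
\begin{equation}\label{principle}
\cL W^i\sim i\gamma E_0+\text{lower order}\quad\Longrightarrow\quad
\gamma\in\R,\quad \cL W^i=\gamma W^i,\quad \cL\psi=\gamma\psi .
\end{equation}
Indeed, $\cL W^i$ solves \eqref{AP} with $c=i\gamma$, so it equals
$W^{i\gamma}$. By Lemma \ref{lem:periods},
\[
\psi^{-1}\re(i\gamma)=\Pi_-(\cL W^i)=\cL\,\Pi_-(W^i)=0 .
\]
So $\gamma$ is real and $W^{i\gamma}=\gamma W^i$. Applying $\Pi_+$ gives the
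last identity in \eqref{principle}.

First take $\cL=\dbar\dee$. By \eqref{Ek}, $\gamma=\dbar\xi_1=q$. Hence $q$ is
real and $\dbar\dee\psi=q\psi$. The coefficient of $E_{-1}$ in
$\dbar\dee W^i=qW^i$ gives $\dbar\dee\xi_1+\dbar\xi_2=\xi_1\dbar\xi_1$. In
other words,
\[
H=\dee\xi_1+\xi_2-\tfrac12\xi_1^2
\]
is holomorphic in $x$.

Next take $\cL=\dee_t-\dee^3-\dbar^3+3u\dee+3\bar u\dbar$. By \eqref{Ek}, the
expansion of $-i\cL W^i$ begins with
\[
3(u-\dee\xi_1)E_1+3(u\xi_1-\dee^2\xi_1-\dee\xi_2)E_0=-3(\dee H)E_0 .
\]
Thus $\gamma=-3\dee H$ is both real and holomorphic in $x$, so it depends only
on $t$. We have shown that
\begin{equation}\label{lax}
\dbar\dee\psi=q\psi,\qquad
\psi_t=\bigl(\dee^3-3u\dee+\dbar^3-3\bar u\dbar+\gamma(t)\bigr)\psi .
\end{equation}

Clearly $\dbar u=\dee q$. This and the first equation in \eqref{lax} give
\[
\dbar\dee(u\dee\psi)=\dee\bigl(\dee q\,\dee\psi+uq\psi\bigr),\qquad
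\dbar\dee\,\dee^3\psi=\dee^3(q\psi),
\]
and hence
\[
(\dbar\dee-q)(\dee^3-3u\dee)\psi=\bigl(\dee^3q-3\dee(uq)\bigr)\psi .
\]
Add the complex conjugate and use $(\dbar\dee-q)\psi_t=q_t\psi$. Dividing by
$\psi$ yields \eqref{NV}.
\end{proof}

\section{Continuity of the Airy solutions}\label{sec:cont}

We now estimate the periods independently of the support of $f$. Fix $B\ge1$.
Let $\cK_c$ be the set of pairs $\bd=(b,\eta)$ such that
\[
b=\dee f\ \text{ for some real }f\in C_c^\infty(\C),\qquad \|b\|_5\le B,
\qquad \eta\in\C,\quad|\eta|\le B .
\]
Let $\cK$ be its closure in $C^4_{\loc}\times\C$. This is a compact metric
space, and its elements need not decay. For $\bd\in\cK$ we have
$\dbar b=\dee\bar b$. We associate to $\bd$ the function
\[
p=P_0|b|^2+\eta z .
\]
By Lemma \ref{lem:P0}, the map $\bd\mapsto p$ is continuous into $C^4_{\loc}$,
and
\begin{equation}\label{pest}
|p|\le C|z|\ell,\qquad |\nabla p|\le C\ell,\qquad
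|\nabla^jp|\le C\quad(j=2,3,4).
\end{equation}
Constants in this section may depend on $B$ but not on $\bd$.

We will also differentiate with respect to a parameter. A family
$\bd_y\in\cK_c$ is \emph{admissible} if it is smooth in $y\in\R^2$, $|y|<1$,
and for each $k\geq1$ there is a constant $B_k$ such that
\begin{equation}\label{adm}
\|\dee_y^\alpha b\|_3\le B_k,\qquad |\dee_y^\alpha p|\le B_k\ell,\qquad
\|\nabla\dee_y^\alpha p\|_3\le B_k\qquad(1\le|\alpha|\le k).
\end{equation}

\subsection{A normal form}
Let $\rho$ be large and let $\chi_\rho=\chi(\cdot/\rho)$. Define
\[
Z=z+\chi_\rho\frac pz,\qquad \sigma=1-\chi_\rho\frac{b^2}{2Z},\qquad
V=\frac{U(Z)^{-1}}{\dee Z}\quad(|z|\ge\rho),
\]
and
\[
Q_0=-\chi_\rho\bar b\sigma V,\qquad Q_1=-(\dee Q_0)V,\qquad
Q_2=-(\dee Q_1)V,\qquad Q=Q_0+Q_1+Q_2 .
\]
For $|z|\le\rho$ we understand that $Z=z$, $\sigma=1$ and $Q=0$. By
\eqref{pest}, $|Z-z|\le C\ell$ and $|\dee Z-1|\le C\ell/\jb z$, so the
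definitions make sense for $\rho$ large. We look for solutions of the form
\begin{equation}\label{ansatz}
W=\cW_\bd\nu:=\sigma\nu\bA(Z)+\overline{\nu Q\bA(Z)}
=\bigl(\sigma\nu+\overline{\nu Q}\,M(Z)\bigr)\bA(Z).
\end{equation}
Using $\bA'=U\bA$, we find that
$\dbar W+b\overline W=(\cT_\bd\nu)\bA(Z)$, where
\begin{equation}\label{T}
\cT_\bd\nu=\sigma\dbar\nu+\nu R_1+\overline{(\dee\nu\,Q+\nu R_2)}\,M(Z)
\end{equation}
and
\[
R_1=\dbar\sigma\,I+\sigma\,\dbar Z\,U(Z)+bQ,\qquad
R_2=\dee Q+\dee Z\,QU(Z)+\bar b\sigma I .
\]

\begin{lemma}\label{lem:nf}
For $\rho$ large, and with $C$ independent of $\rho$,
\[
|M(Z)|_*\le C,\qquad |\sigma-1|+|Q|_*\le C\jb z^{-1/2},\qquad
|R_1|_*+|R_2|_*\le C_\rho\,\ell\jb z^{-3/2}.
\]
In an admissible family, the $y$-derivatives of order at most $k$ of these
functions obey the same bounds, with constants that also depend on $k$ and
$B_k$.
\end{lemma}

\begin{proof}
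We may assume that $|z|\ge\rho$. All $O$-terms refer to $|\cdot|_*$, and $U$
stands for $U(Z)$. By \eqref{pest} and \eqref{adm}, each of
\[
Z/z-1,\qquad \nabla(Z-z),\qquad \dee_y^\alpha Z\ \ (\alpha\ne0),\qquad
\sigma-1
\]
is $O(\ell/|z|)$. The same is true of their derivatives in $y$ and $z$,
provided that at most four $z$-derivatives fall on $p$ and at most three on
$b$. No more than this are used below.

The bound for $M(Z)$ is Lemma \ref{lem:M}. Those for its $y$-derivatives follow
by induction from
\[
\dee_yM(Z)=\overline{U\,\dee_yZ}\,M(Z)-M(Z)\,U\,\dee_yZ,
\]
since $U\dee_y^\alpha Z=O(\ell|z|^{-1/2})$.

The only nonconstant entry of $U^{-1}$ is $1/Z$, in the upper right corner. So
the derivatives of $U^{-1}$ are $O(|z|^{-3/2})$. It follows that $V-U^{-1}$ and
the derivatives of $V$ are $O(\ell|z|^{-3/2})$. Hence $Q_j$ and $\dee Q_j$ are
$O(|z|^{-(j+1)/2})$. The sum defining $R_2$ telescopes to
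\[
R_2=\dee Q_2+(1-\chi_\rho)\bar b\sigma I,
\]
which has the required bound.

Finally, let $|z|\ge2\rho$. Then $\dbar Z=|b|^2/z$, and $U=ZU^{-1}$. Modulo
$O(\ell|z|^{-3/2})$ we have
\[
\dbar\sigma=-\frac{b\,\dbar b}Z,\qquad
\sigma\,\dbar Z\,U=|b|^2U^{-1},\qquad
bQ=-|b|^2U^{-1}+\frac{b\,\dee\bar b}Z\,I .
\]
These terms cancel in $R_1$ because $\dbar b=\dee\bar b$. Every remainder in
this computation has $y$-derivatives of the same size, by the first paragraph.
\end{proof}

Let $\cX$ and $\cY$ be the spaces of $\C^2$-valued functions with the norms
\[
\|\nu\|_\cX=\bigl\||\nu|_*\bigr\|_{L^2_{-1/2}}
+\bigl\||\nabla\nu|_*\bigr\|_{L^2_{1/2}},\qquad
\|g\|_\cY=\bigl\||g|_*\bigr\|_{L^2_{1/2}} .
\]
Lemma \ref{lem:iso}, with $\delta=-3/4$ for the first component and
$\delta=-1/4$ for the second, shows that $\dbar:\cX\to\cY$ is an isomorphism.

By Lemma \ref{lem:nf}, the first-order part of $\cT_\bd$ differs from $\dbar$
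by an operator of norm $O(\rho^{-1/2})$. We now fix $\rho$, depending only on
$B$, so that this part is invertible and so that the map $\nu\mapsto W$ in
\eqref{ansatz} is invertible at each point. The zeroth-order part of $\cT_\bd$
is compact, by Rellich's theorem and because $|R_j|_*=o(\jb z^{-1})$. Thus
\emph{$\cT_\bd:\cX\to\cY$ is Fredholm of index zero.}

Furthermore, \emph{$\bd\mapsto\cT_\bd$ is continuous in the operator norm.}
Indeed, the coefficients $\sigma-1$, $\overline QM(Z)$, $\jb zR_1$ and
$\jb z\overline{R_2}M(Z)$ depend continuously on $\bd$ on compact sets, and in
the norm $|\cdot|_*$ they tend to zero at infinity uniformly in $\bd$.

The next lemma relates \eqref{ansatz} to the Airy problem. For $\bd\in\cK_c$,
Liouville's theorem gives constants $p_\infty$ and $x_\infty$ with
\begin{equation}\label{pinf}
p=P|b|^2+p_\infty-x_\infty z .
\end{equation}

\begin{lemma}\label{lem:match}
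Let $\bd\in\cK_c$, $g\in C_c^\infty(\C)$ and $\nu\in(c,0)+\cX$. Suppose that
$W=\cW_\bd\nu$ satisfies $\dbar W+(b+g)\overline W=0$. Then $W$ is the solution
$W^c(\cdot\,;x_\infty,1/3)$ of \eqref{AP} with $a=b+g$, and
\[
\lim_{z\to\infty}z\mu_2=c\,p_\infty+\frac1\pi\int\dbar\nu_2\,dm .
\]
\end{lemma}

\begin{proof}
Outside the supports of $b$ and $g$, and for $|z|>2\rho$, we have $\sigma=1$,
$Q=0$ and $\dbar Z=0$. So $W=\nu\bA(Z)$ and $\nu$ is holomorphic there. By
Lemma \ref{lem:iso},
\[
\nu=(c,0)+\frac1{\pi z}\int\dbar\nu\,dm+O(z^{-2}).
\]
By \eqref{pinf}, $Z=z-x_\infty+p_\infty/z+O(z^{-2})$. Integrating $\bA'=U\bA$
along the segment from $z-x_\infty$ to $Z$ gives $\bA(Z)=J\bA(z-x_\infty)$ with
\[
\bigl|J-I-p_\infty z^{-1}U(z)\bigr|_*=O(|z|^{-1}).
\]
Thus $J_{11}$ and $J_{22}$ tend to $1$, $J_{21}$ is bounded, and
$zJ_{12}\to p_\infty$. Both assertions follow from $\mu=\nu J$.
\end{proof}

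\subsection{A vanishing theorem}
We first note a pointwise bound. Let $W=\cW_\bd\nu$. Each $w_j$, including
$w_2$, is obtained from the first formula in \eqref{ansatz} on replacing $\bA$
by the column $(A_j,A_j')^T$. Since $|Z-z|\le C\ell$, \eqref{Ai2} gives
\begin{equation}\label{envelope}
|w_j(z)|\le C|\nu(z)|_*\,e^{-h_j(z)+C\jb z}.
\end{equation}

\begin{lemma}\label{lem:product}
Let $\bd\in\cK$, let $0\ne\nu\in\ker\cT_\bd$, and put $W=\cW_\bd\nu$. Let
$v_0,v_1$ be solutions of $\dbar v=\bar b\bar v$ on $\C$, not both zero. Then
$\bar w_0v_0+\bar w_1v_1\not\equiv0$.
\end{lemma}

\begin{proof}
All of the functions $w_j$ and $v_j$ are $C^1$ by elliptic regularity, and each
satisfies $|\dbar w|\le B|w|$. We first show that an inequality
\begin{equation}\label{compare}
|w_j|\le Ce^{C|z|}|w_l|,\qquad j\ne l,
\end{equation}
forces $w_j\equiv0$. By \eqref{envelope}, it implies
\[
\log|w_j|\le\log|\nu|_*-\max(h_j,h_l)+C\jb z .
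\]
Suppose that $w_j(z_0)\ne0$, and take means over $|z-z_0|<r$ for large $r$. The
mean of $\log|\nu|_*$ is bounded above, by Jensen's inequality and because
$\nu\in\cX$. The function $\max(h_j,h_l)$ equals $|h_0|$ on two of the three
sectors and $-|h_0|$ on the third. Its mean is therefore at least $cr^{3/2}$
for some $c>0$. This contradicts Lemma \ref{lem:sim}(i).

If one of $w_0,w_1,w_2$ vanished identically, the other two would have equal
moduli, and so $W$ would vanish. Hence $w_0$ and $w_1$ have isolated zeros.

Now suppose that $\bar w_0v_0+\bar w_1v_1\equiv0$. Then $v_0$ and $v_1$ are
both nontrivial. Off a closed discrete set, the function
\[
g=\frac{w_1}{w_0}=-\overline{\Bigl(\frac{v_0}{v_1}\Bigr)}
\]
is $C^1$ and nonzero. The first expression gives $|\dbar g|\le2B|g|$, and the
second gives $|\dee g|\le2B|g|$. So $\log|g|$ has a bounded gradient off a
discrete set, and it therefore grows at most linearly. This gives
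\eqref{compare} with $j=1$ and $l=0$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:inv}
For every $\bd\in\cK$ the operator $\cT_\bd$ is invertible. Its inverse is
norm-continuous in $\bd$ and uniformly bounded on $\cK$.
\end{proposition}

\begin{proof}
Since the index is zero and $\cK$ is compact, it is enough to prove
injectivity. For complex $g\in C_c^\infty(\C)$ put
\[
\mathcal S_{\bd}(g)\nu=g\,\overline{\cW_\bd\nu}\;\bA(Z)^{-1}.
\]
The equation $(\cT_\bd+\mathcal S_\bd(g))\nu=0$ says that $W=\cW_\bd\nu$ solves
$\dbar W+(b+g)\overline W=0$. By Lemma \ref{lem:match} with $c=0$ and
Proposition \ref{prop:airy},
\begin{equation}\label{inj}
\cT_{\bd'}+\mathcal S_{\bd'}(g)\ \text{ is injective for all }
\bd'\in\cK_c\text{ and }g\in C_c^\infty(\C).
\end{equation}

Suppose that $\bd\in\cK$ and $0\ne\nu^0\in\ker\cT_\bd$. Put
$W^0=\cW_\bd\nu^0$. We claim that
\begin{equation}\label{transv}
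\operatorname{Ran}\cT_\bd+\{\mathcal S_\bd(g)\nu^0:g\in C_c^\infty(\C)\}=\cY .
\end{equation}
The left side is closed, since it contains a closed subspace of finite
codimension. If it is not all of $\cY$, it is annihilated by a nonzero
functional, which we may write as
\[
F\mapsto\re\int F\,\bA(Z)\,v\,dm
\]
for a column $v=(v_0,v_1)^T\in L^2_{\loc}$. The map $\cW_\bd$ is pointwise
invertible with $C^1$ coefficients. Thus
$\re\int(\dbar W+b\overline W)v\,dm=0$ for every test function $W$, which means
that $\dbar v=\bar b\bar v$. Also $\re\int g\,\overline{W^0}v\,dm=0$ for every
complex $g$, so $\overline{W^0}v\equiv0$. This contradicts Lemma
\ref{lem:product} and proves \eqref{transv}.

Let $\cX_1$ be a closed complement of $\ker\cT_\bd$. By \eqref{transv}, there
is a finite-dimensional real subspace $\mathcal E\subset C_c^\infty(\C)$ which
$g\mapsto\mathcal S_\bd(g)\nu^0$ maps isomorphically onto a complement of
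$\operatorname{Ran}\cT_\bd$. For $\bd'\in\cK$ consider
\[
\Psi_{\bd'}:\mathcal E\times\cX_1\to\cY,\qquad
\Psi_{\bd'}(g,\nu)=\bigl(\cT_{\bd'}+\mathcal S_{\bd'}(g)\bigr)(\nu^0+\nu).
\]
This is a quadratic polynomial whose coefficients are norm-continuous in
$\bd'$. For $\bd'=\bd$ it vanishes at the origin, and its derivative there is
an isomorphism. By the implicit function theorem, $\Psi_{\bd'}$ has a zero
$(g,\nu)$ for every $\bd'$ near $\bd$. Since $\cK_c$ is dense, we may take
$\bd'\in\cK_c$. As $\nu^0+\nu\ne0$, this contradicts \eqref{inj}.
\end{proof}

\subsection{Continuous dependence of the periods}
Formula \eqref{T} also applies to the constant row $(c,0)$. By Lemma
\ref{lem:nf}, $|\cT_\bd(c,0)|_*\le C|c|\,\ell\jb z^{-7/4}$, so
$\cT_\bd(c,0)\in\cY$. Put
\begin{equation}\label{nuc}
\nu^c_\bd=(c,0)-\cT_\bd^{-1}\bigl[\cT_\bd(c,0)\bigr],\qquad
W_\bd^c=\cW_\bd\nu^c_\bd .
\end{equation}
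Then $W^c_\bd$ solves $\dbar W+b\overline W=0$. Define
\[
\Phi_+(\bd)=\Pi_+(W^i_\bd),\qquad \Phi_-(\bd)=\Pi_-(W^1_\bd),
\]
where the periods \eqref{periods} are formed with the real function $f$
satisfying $\dee f=b$ and $f(0)=0$.

\begin{corollary}\label{cor:Phi}
The functions $\Phi_\pm$ are continuous on $\cK$, and $\Phi_\pm(0,0)=1$. In an
admissible family, $|\dee_y^\alpha\Phi_\pm(\bd_y)|\le C(k,B,B_k)$ for
$|\alpha|\le k$.
\end{corollary}

\begin{proof}
By dominated convergence, $\cT_\bd(c,0)$ is continuous in $\bd$ with values in
$\cY$. By Proposition \ref{prop:inv}, $\nu^c_\bd-(c,0)$ is then continuous and
bounded in $\cX$. In an admissible family, Lemma \ref{lem:nf} shows that
$\cT_{\bd_y}$ and $\cT_{\bd_y}(c,0)$ are smooth in $y$ in norm, and it bounds
their derivatives. Differentiating \eqref{nuc} gives
$\|\dee_y^\alpha(\nu^c_{\bd_y}-(c,0))\|_\cX\le C(k,B,B_k)$.

Since $|f|\le C|z|$, estimate \eqref{envelope} gives
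\[
e^{\pm f}|w_j|\le C|\nu|_*\,e^{-|z|^{3/2}/2}\quad\text{on }\Gamma_j .
\]
A $y$-derivative falling on $e^{\pm f}$ or on the coefficients of $\cW_\bd$
costs at most a power of $\jb z$, so the same bound applies to it. Now use the
trace theorem on unit segments of $\Gamma_j$. It shows that
$\nu\mapsto\Pi_\pm(\cW_\bd\nu)$ is a bounded functional on $\C^2\oplus\cX$,
continuous in $\bd$, with bounded $y$-derivatives. This proves the continuity
and the estimates. Finally, $W^c_{(0,0)}=cA$, so $\Phi_\pm(0,0)=1$ by
\eqref{Ai1}.
\end{proof}

\section{Solving the Novikov-Veselov equation}\label{sec:solve}

Let $f\in C_c^\infty(\C)$ be real, let $b=\dee f$, and let $\psi,q,u$ be as in
Section \ref{sec:sym}. Put $p^0=P|b|^2$. It differs from $P_0|b|^2$ by a
function $c_0+c_1z$, so it obeys \eqref{P0} with $g=|b|^2$.

For $x',x\in\C$ and $\eps=(3t)^{1/3}$, define
$\bd(x',x,t)=(\tilde b,\eta)$ by
\[
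\tilde b(z)=\eps\,b(x'+\eps z),\qquad
\eta=\eps^2\,\dee p^0(x')-\frac{x-x'}\eps .
\]
The function associated with this pair is
\begin{equation}\label{ptilde}
\tilde p(z)=\eps\bigl[p^0(x'+\eps z)-p^0(x')\bigr]-\frac{x-x'}\eps\,z .
\end{equation}
So $x_\infty=(x-x')/\eps$ and $p_\infty=-\eps p^0(x')$ in \eqref{pinf}.
Whenever $\bd(x',x,t)\in\cK_c$, the scaling \eqref{scale} and Lemmas
\ref{lem:periods} and \ref{lem:match} give
\begin{equation}\label{psiPhi}
\psi(x,t)^{\pm1}=e^{\pm f(x')}\,\Phi_\pm\bigl(\bd(x',x,t)\bigr).
\end{equation}

We are free to choose $x'$. This matters because $\dee p^0$ is not bounded in
terms of the norms $\|b\|_n$. It is the part of the transport velocity that is
produced by distant regions, and we choose $x'$ so as to follow it.

\begin{lemma}\label{lem:apriori}
For $n\ge0$ and $0<t\le T$,
\[
\|\nabla\log\psi(t)\|_{n+1}+\|q(t)\|_n\le C\bigl(n,T,\|\nabla f\|_{n+6}\bigr).
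\]
\end{lemma}

\begin{proof}
Fix $(x,t)$. The function $\dee p^0$ is continuous and bounded. By Brouwer's
theorem there is an $x'$ with $x'+3t\,\dee p^0(x')=x$. For $|y|<1$ let
$\bd_y=\bd(x'+y,x+y,t)$. Its second component is
\[
\eta_y=\eps^2\bigl[\dee p^0(x'+y)-\dee p^0(x')\bigr].
\]
By \eqref{P0}, $\bd_y\in\cK_c$ for some $B$ depending only on $T$ and
$\|b\|_5$. The last term of \eqref{ptilde} does not depend on $y$. Hence, for
$\alpha\ne0$,
\[
\dee_y^\alpha\tilde p(z)
=\eps\,\dee_y^\alpha\bigl[p^0(x'+y+\eps z)-p^0(x'+y)\bigr].
\]
By \eqref{P0} again, the family is admissible, with $B_k$ depending only on
$k$, $T$ and $\|b\|_{k+4}$.

Corollary \ref{cor:Phi}, with $k=n+2$, now bounds the derivatives of
$\Phi_\pm(\bd_y)$ of order at most $n+2$. By \eqref{psiPhi}, $\Phi_+$ is
positive and $\Phi_+\Phi_-=1$, so $\Phi_+$ is also bounded below. Since
\[
\log\psi(x+y,t)=f(x'+y)+\log\Phi_+(\bd_y),
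\]
the estimate for $\log\psi$ follows. The estimate for $q$ follows from
$q=\dbar\dee\log\psi+|\dee\log\psi|^2$.
\end{proof}

\begin{lemma}\label{lem:cauchy}
Let $q_0=e^{-f}\dbar\dee e^f$. Some shift of $(q,u)$ extends to a normalized
classical solution on $[0,\infty)$ with initial value $q_0$. It satisfies the
bound for $q$ in Lemma \ref{lem:apriori}, and it satisfies \eqref{pos} at every
time.
\end{lemma}

\begin{proof}
In this proof constants may depend on $f$ and $T$. Take $x'=x$. Then
$\bd=\bd(x,x,t)$ lies in a fixed set $\cK_c$ for all $x$ and all $0<t\le T$,
and $\bd\to(0,0)$ as $t\to0$. By \eqref{psiPhi} and Corollary \ref{cor:Phi},
$\psi(x,t)\to e^{f(x)}$. By Lemma \ref{lem:apriori} the convergence holds in
$C^\infty_{\loc}$. Hence $q(t)\to q_0$ in $C^\infty_{\loc}$.

We next bound $u$. Let $\nu=\nu^i_\bd$. Under \eqref{scale}, the limit of
$z\mu_2$ is divided by $\eps^2$. So \eqref{xi} and Lemma \ref{lem:match} give
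\[
|\xi_1(x,t)|=\frac1\eps\,
\Bigl|-i\eps p^0(x)+\frac1\pi\int\dbar\nu_2\,dm\Bigr| .
\]
The function $\dbar\nu_2$ is bounded in $L^2$. It is supported in
$\{|z|\le2\rho\}\cup\operatorname{supp}\tilde b$, a set of area $O(\eps^{-2})$.
By the Cauchy-Schwarz inequality, $|\xi_1|\le C\eps^{-2}\le Ct^{-2/3}$,
uniformly in $x$. Since $\dbar\xi_1=q$, Liouville's theorem gives
\[
\xi_1(x,t)=P_0q(x,t)+\xi_1(0,t)+u(0,t)\,x .
\]
Therefore $u$ satisfies \eqref{uform}. Taking $x=1$ shows that
$|u(0,t)|\le Ct^{-2/3}$.

Thus $u$ is uniformly Lipschitz in $x$, and $u(0,t)$ is integrable at $t=0$.
The equation $\dot s=3u(s,t)$ therefore has a solution which is continuous on
$[0,\infty)$ and $C^1$ on $(0,\infty)$, with $s(0)=0$. The shift \eqref{shift}
solves \eqref{NV} for $t>0$ and has $u^s=\dee P_0q^s$. As $t\to0$, both $q^s$
and $u^s$ converge in $C^\infty_{\loc}$, by Lemma \ref{lem:P0}. By \eqref{NV},
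so does $\dee_tq^s$.

Finally, \eqref{pos} holds for $q(t)$ because $\psi>0$. Indeed, the quadratic
form equals $\frac14\int\psi^2|\nabla(\varphi/\psi)|^2\,dm$.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Uniqueness is Proposition \ref{prop:uniq}. Equation \eqref{NV} is invariant
under $(x,t)\mapsto(-x,-t)$, so it is enough to consider $t\ge0$.

For a bounded potential, \eqref{pos} implies the existence of a positive
solution of $\dbar\dee\psi_0=q_0\psi_0$. This is the Allegretto-Piepenbrink
theorem \cite[Theorem 2.12]{CFKS}. Write $\psi_0=e^f$ with $f(0)=0$. Harnack's
inequality and the interior $W^{k,r}$ estimates \cite[Chapters 8 and 9]{GT},
applied on unit discs, give
\[
\|\nabla f\|_{n+6}\le C\bigl(n,\|q_0\|_{n+6}\bigr).
\]
Let $f_k$ be a mollification of $f$ at scale $1/k$, multiplied by
$1-\chi(x/k)$. Since $|f(x)|\le C|x|$, we have
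$\|\nabla f_k\|_{n+6}\le C\|\nabla f\|_{n+6}$. Also $f_k\to f$ in $C^2_{\loc}$.

Let $(q_k,u_k)$ be the solutions that Lemma \ref{lem:cauchy} associates with
$f_k$. They satisfy \eqref{bound} uniformly in $k$. By \eqref{uform} and
\eqref{NV}, $|\dee_tq_k|\le C\ell$ on $[0,T]$. Since $n\ge4$, the
Arzel\`a-Ascoli theorem gives a subsequence converging in
$C([0,T];C^3_{\loc})$, for every $T$, to a limit $q$ with $q(0)=q_0$. By Lemma
\ref{lem:P0}, $u_k\to u=\dee P_0q$ in $C([0,T];C^2_{\loc})$. Passing to the
limit in the time-integrated equation shows that $(q,u)$ is a normalized
classical solution. Both \eqref{pos} and \eqref{bound} survive the limit.

The same compactness argument applies to the solutions arising from any
sequence of data as in the last sentence of the theorem. By uniqueness, the
only possible limit is $(q,u)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:E}]
Apply Theorem \ref{thm:main} to $q_0=v_0-E$.
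\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:AP}]
The normalization $u(0,t)=0$ is not invariant under translations, so we first
replace it by a condition that is. For smooth $g$ which is $O(\ell)$ together
with its derivatives, put
\[
\mathcal Ng=\kappa_0*\dee^2g+(\dee^2\kappa_1)*g .
\]
Then $\mathcal Ng=O(\ell)$ and $\dbar\mathcal Ng=\dee^2g$. For a solution of
\eqref{NV} with $q(t)\in C_b^\infty$ we have
$\mathcal Nq=\dee^2P_0q=\dee u$. Let
\[
\mathcal F(q,u)=\dee^3u+\dbar^3u-3\mathcal N(uq)-3\dee(\bar uq).
\]
By \eqref{NV}, $\dbar\mathcal F=\dee q_t$. Hence
$u(t)-u(0)-\int_0^t\mathcal F\,dt'$ is entire and $O(\ell)$, so it is a
function $\vartheta(t)$ of time alone.

For the normalized solution, $\vartheta$ is $C^1$. Under a shift,
\[
\mathcal F(q^s,u^s)
=\bigl[\mathcal F(q,u)+\dot s\,\dee u+\overline{\dot s}\,\dbar u\bigr](x+s,t),
\]
so $\vartheta(t)$ is replaced by
$\vartheta(t)-\frac13(\dot s(t)-\dot s(0))$. Every solution is a shift of the
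normalized one. It follows that there is exactly one solution with initial
value $(q_0,u_0)$ such that
\begin{equation}\label{frame}
u_t=\mathcal F(q,u).
\end{equation}
This condition is invariant under translations. By \eqref{uform} and
\eqref{bound}, $|\mathcal F(0,t)|\le C(1+|u(0,t)|)$ for $|t|\le T$. Gronwall's
inequality therefore bounds $u(0,t)$ and $u_t(0,t)$ in terms of $T$,
$|u_0(0)|$ and the norms of $q_0$.

Let $\mathcal H$ be the closure of the set of translates of $(q_0,u_0)$ in the
uniform norm. It is compact, and its elements satisfy the same hypotheses and
bounds as $(q_0,u_0)$. For an element of $\mathcal H$, let $\Theta_t$ be the
value at $(0,t)$ of the corresponding solution satisfying \eqref{frame}. By the
Arzel\`a-Ascoli theorem, dominated convergence and uniqueness, $\Theta_t$ is
continuous on $\mathcal H$. By translation invariance,
\[
(q,u)(x,t)=\Theta_t\bigl((q_0,u_0)(\cdot+x)\bigr).
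\]
A function of $x$ of this form is almost periodic, and its frequencies lie in
the group generated by those of $(q_0,u_0)$.
\end{proof}

\section{Conclusion}\label{sec:open}

Nonnegativity of the Schr\"odinger operator guarantees global existence for NV
with smooth bounded data, whatever their behavior at infinity. Our proof leaves
the growth of the solution undetermined, because the constant in \eqref{bound}
comes from a compactness argument. A quantitative form of Proposition
\ref{prop:inv} would give a rate, and it would be interesting to know whether
the growth is at most polynomial in $T$.

The loss of six derivatives is unlikely to be sharp, although some loss is to
be expected, since the linear flow is unbounded on $L^\infty$. Finally, the
KP~II equation is a formal limit of \eqref{NVE} as $E\to-\infty$ \cite{Gri}. In
that regime the hypothesis of Corollary \ref{cor:E} becomes automatic. Our
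estimates are not uniform in this limit, and we do not know whether Theorem
\ref{thm:main} has a counterpart for KP~II.

\appendix

\section{Uniqueness of Bounded Solutions}\label{app}

No spectral condition is needed here. For $R\ge1$ let
\[
w(x)=\jb{x/R}^{-3},\qquad \|g\|_w^2=R^{-2}\int w|g|^2\,dm .
\]
Note that $|\nabla^jw|\le C_j(R+|x|)^{-j}w$, and that $\|1\|_w$ does not depend
on $R$.

\begin{lemma}\label{lem:weight}
Suppose that $d$ is bounded, $g=O(\ell)$, $\dbar g=\dee d$ and
$\int wg\,dm=0$. Then $\|g\|_w\le C\|d\|_w$, with $C$ independent of $R$.
\end{lemma}

\begin{proof}
By scaling we may take $R=1$, so that $\|\cdot\|_w$ is the norm of
$L^2_{-3/2}$. Both $(1-\chi)d$ and $\chi d/x^2$ are bounded in $L^2_{1/2}$ by
$C\|d\|_w$. By Lemma \ref{lem:iso} with $\delta=-1/2$, the function
\[
g_1=\dee P\bigl((1-\chi)d\bigr)+\dee\bigl(x^2P(\chi d/x^2)\bigr)
\]
satisfies $\|g_1\|_w\le C\|d\|_w$ and $\dbar g_1=\dee d$. The difference
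$g-g_1$ is entire and lies in $L^2_{-3/2}$, so it is constant. Since $g$ is
orthogonal to the constants, $\|g\|_w\le\|g_1\|_w$.
\end{proof}

\begin{proposition}\label{prop:uniq}
Two normalized classical solutions with the same initial datum coincide on
their common interval of existence.
\end{proposition}

\begin{proof}
Let $(q_1,u_1)$ and $(q_2,u_2)$ be two such solutions on $[0,T]$. Constants
below are independent of $R$. We compare the solutions in a frame adapted to
the scale $R$. Let $s=s_R$ solve
\[
\dot s\int w\,dm=3\int w(x)\bigl[u_2(x+s,t)-u_1(x,t)\bigr]\,dm(x),
\qquad s(0)=0 .
\]
The right side is Lipschitz in $s$, by \eqref{uform}. Put $d=q_1-q_2^s$ and
$g=u_1-u_2^s$. Then $\dbar g=\dee d$ and $\int wg\,dm=0$, so Lemma
\ref{lem:weight} applies. Moreover,
\[
d_t=(\dee^3+\dbar^3)d-6\re\dee(u_1d)-6\re\dee(q_2^sg).
\]
Multiply this equation by $R^{-2}wd$ and integrate. All terms are integrable,
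since $u_1$ and $g$ are $O(\ell)$. We estimate the three terms in turn.

The operator $\dee^3+\dbar^3$ is real and skew-symmetric, and its commutator
with $w$ has order two, with coefficients $O(w/R)$. After one integration by
parts, the first term is therefore at most
$CR^{-1}(\|\nabla d\|_w^2+\|d\|_w^2)$.

For the second term, $d$ is real, so
\[
\int wd\,\dee(u_1d)\,dm=\frac12\int(w\,\dee u_1-u_1\dee w)\,d^2\,dm .
\]
Since $|\nabla u_1|\le C$ and $|u_1|\le C|x|$, this term is at most
$C\|d\|_w^2$.

For the third term let $\varphi=wq_2^s$, so that $|\nabla\varphi|\le Cw$. Using
$\dee d=\dbar g$, we find
\[
\int\varphi\,d\,\dee g\,dm
=-\int(\dee\varphi)\,d\,g\,dm+\frac12\int(\dbar\varphi)\,g^2\,dm .
\]
Hence the third term is at most $C(\|d\|_w^2+\|g\|_w^2)\le C\|d\|_w^2$.

Let $e=\|d\|_w^2$. Since $\|d\|_3$ is bounded, interpolation on unit squares
and H\"older's inequality give $\|\nabla d\|_w^2\le Ce^{2/3}$. By Young's
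inequality,
\[
\dot e\le Ce+CR^{-1}e^{2/3}\le C'e+C'R^{-3},\qquad e(0)=0 .
\]
So $e\le CR^{-3}$ on $[0,T]$, and therefore
\[
\int_{|x|<R}\bigl(d^2+|g|^2\bigr)\,dm\le CR^{-1}.
\]
The functions $d$ and $g$ are uniformly Lipschitz in $x$. Hence they tend to
zero as $R\to\infty$, uniformly for $x$ in compact sets and $t\in[0,T]$.

Finally, $u_1(0,t)=0$ gives $\dot s=3u_2(s,t)+3g(0,t)$, and $u_2(0,t)=0$ gives
$|u_2(s,t)|\le C|s|$. By Gronwall's inequality, $s_R\to0$ uniformly. Thus
$q_1=q_2$, and $u_1=u_2$ by \eqref{uform}.
\end{proof}

\end{document}
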